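\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\newtheorem{corollaryx}[theoremx]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hyp}{\mathbb{H}^2}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{The rank problem for discrete subgroups of $\Isom(\Hyp)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the minimal number of generators of every finitely generated discrete group of isometries of the hyperbolic plane that contains a reflection. The answer is a formula in the signature, with three explicit families of exceptions. In particular, we determine the rank of the reflection group of every compact hyperbolic Coxeter polygon.
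\end{abstract}

\maketitle

\section{Introduction}

The \emph{rank} of a group is the least size of a generating set. In 1975 Peczynski, Rosenberger and Zieschang \cite{PRZ} computed it for the cocompact discrete subgroups of $\Isom(\Hyp)$ without reflections. Groups with reflections behave much less regularly, and their ranks have been found only in part. Kaufmann and Zieschang \cite{KZ} observed that the standard generating sets need not be minimal, and Weidmann iterated their observation to obtain Coxeter groups with large labels and unexpectedly small rank (see \cite[\S3]{CW}). Klimenko and Sakuma \cite{KS} classified the 2-generated discrete subgroups of $\Isom(\Hyp)$, and so found the rank of every triangle reflection group. The closest result to ours is due to Weidmann \cite{Wei}, who computed the ranks of Coxeter groups that are trees of dihedral groups, and solved the rank problem for ``sufficiently complicated'' Fuchsian groups.

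A basic remaining case is the group generated by the reflections in the sides of a compact $k$-gon with angles $\pi/m_1,\dots,\pi/m_k$, where $k\ge4$. Its rank is known to be $k$ if the $m_i$ have a common prime factor \cite{KZ,LM}, or if they are all at least $6\cdot2^k$ \cite{CW}. The introduction of \cite{CW} lists the known results on ranks of Coxeter groups.

In this paper we solve the rank problem with no restriction on the signature. Let $G$ be a finitely generated discrete subgroup of $\Isom(\Hyp)$, and let $\cO=\Hyp/G$. The boundary of the surface underlying $\cO$ is divided by its corners into \emph{mirrors}; a boundary component without corners is a single mirror. A corner has \emph{order} $m$ if its angle is $\pi/m$. The orders along a boundary component form a \emph{word} in the letters $2,3,4,\dots$, which is \emph{cyclic} if the component is a circle and \emph{linear} otherwise.

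To \emph{expand} a linear word, replace each letter $2^aq$ with $a\ge1$ and $q\ge3$ odd by the two letters $2^a,q$, in this order. A linear word is a \emph{shortcut} if
\begin{itemize}
\item its last letter, called its \emph{head}, is a power of $2$, and no other letter is; and
\item in its expansion, each letter $2^a$ is immediately preceded by $a$ odd letters.
\end{itemize}
For example, $(3,2)$, $(3,5,4)$ and $(3,6,2)$ are shortcuts. A \emph{packing} of a word $w$ is a set of disjoint subwords of consecutive letters, each of which is a shortcut when read in one of the two directions, such that no two heads are adjacent. A packing of a nonempty cyclic word must leave some letter uncovered. Let $\sigma(w)$ be the largest size of a packing of $w$, and let $\sigma$ be the sum of $\sigma(w)$ over the boundary components of $\cO$. Define
\[
\rho=1-\chi+c+M-\sigma,
\]
where $\chi$ is the Euler characteristic of the underlying surface, $c$ is the number of cone points, and $M$ is the number of mirrors.

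\begin{theoremx}\label{main}
Let $G$ be a finitely generated discrete subgroup of $\Isom(\Hyp)$ containing a reflection. Then $\rank G=\rho$, unless $\cO$ is compact of genus $0$ and one of the following holds.
\begin{enumerate}
\item[(E1)] There are no corners, one cone point has odd order, and all others have order $2$.
\item[(E2)] All cone points have order $2$, one boundary circle has word $(2,q)$ with $q$ odd, and the other boundary circles have no corners.
\item[(E3)] $\cO$ is a disc without cone points, its word is $(3,\dots,3,m)$ with $3\nmid m$, and $\sigma=0$.
\end{enumerate}
In these three cases $\rank G=\rho-1$.
\end{theoremx}

A finitely generated discrete group without reflections is either cocompact or a free product of cyclic groups. Hence Theorem~\ref{main}, together with \cite{PRZ} and Grushko's Theorem, gives the rank of every finitely generated discrete subgroup of $\Isom(\Hyp)$.

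\begin{corollaryx}\label{polygon}
The reflection group of a compact hyperbolic polygon with angles $\pi/m_1,\dots,\pi/m_k$ has rank $k-\sigma(w)$, where $w$ is the cyclic word $(m_1,\dots,m_k)$, unless one $m_i$ is not divisible by $3$ and all the others equal $3$. In that case it has rank $k-1$.
\end{corollaryx}

For instance, the quadrilaterals $(3,5,4,7)$ and $(3,5,8,7)$ give groups of rank $3$ and $4$, and the pentagons $(3,3,3,3,5)$ and $(3,3,3,3,6)$ give groups of rank $4$ and $5$.

We now outline the proof. The upper bounds are explicit, and shortcuts are an application of the construction of Kaufmann, Zieschang and Weidmann mentioned above. For the lower bound we map a tree equivariantly to $\Hyp$ and make it as short as possible, counting edges along mirrors as having length zero. Some path that always takes the leftmost turn must intersect itself, and if the resulting loop uses an edge only once then that edge can be replaced. Markowitz \cite[\S3]{Mar} uses such paths and replacements to recognise discrete torsion-free subgroups of $\mathrm{PSL}_2(\R)$; we prove the versions that we need in the presence of rotations and reflections.

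When no replacement is possible, the loop closes up to a covering of $\cO$ with at most one branch point, whose topology bounds the rank from below. For orbifolds without mirrors, Dutra \cite{Dut} represented generating tuples by such \emph{almost covers}, extending work of Louder \cite{Lou}. A Riemann--Hurwitz count then leaves only the three exceptional families.

We also need the ranks of chains and cycles of dihedral groups (Proposition~\ref{words}), from which the non-cocompact case follows. This part overlaps with \cite{Wei}. We claim no novelty for it, or for the cocompact groups already treated in the papers above. Since we use the answer in the specific form given by $\sigma$, we include a proof in Section~\ref{sec:folds}.

\section{Preliminaries}

\subsection{Notation}
The following conventions are used throughout.
\begin{itemize}
\item $G$ is as in Theorem~\ref{main}, and $r=\rank G$.
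\item A \emph{special} point $y$ of an orbifold is a cone point or a corner, and $m(y)$ is its order.
\item If $\cO$ is compact, then it has $k$ corners and $b\ge1$ boundary circles, of which $b_0$ have no corners and $b_+$ have corners. We write $\chi=2-h-b$, so genus $0$ means $h=0$.
\item If $w=(m_1,\dots,m_j)$ is linear, then $|w|=j$ and
\[
W(w)=\gen{s_0,\dots,s_j\mid s_i^2,\ (s_{i-1}s_i)^{m_i}}.
\]
If $w$ is cyclic, then $W(w)$ has a further generator $e$ and the relation $e^{-1}s_0e=s_j$.
\item $\mu(w)=|w|-\sigma(w)$, except that $\mu(w)=1$ for the empty cyclic word.
\item A \emph{pair} is a linear word consisting of an odd letter and a $2$, in either order.
\item Groups act on trees without inversions. We use Bass--Serre theory as in \cite{Ser}.
\end{itemize}
If $\cO$ is compact with boundary words $w_1,\dots,w_b$, then
\begin{equation}\label{eq:rho}
\rho=1-\chi+c+\sum_i\mu(w_i)=1-\chi+c+k+b_0-\sigma .
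\end{equation}

\subsection{Free products and presentations}
Consider a finite connected graph of groups with trivial edge groups. Suppose it has $E$ edges and $V_0$ vertices with trivial group, and let $G_1,\dots,G_j$ be the other vertex groups. By Grushko's Theorem its fundamental group has rank
\begin{equation}\label{eq:grushko}
1+E-V_0+\sum_i(\rank G_i-1).
\end{equation}

If $\cO$ is compact then, by \cite{Mac}, $G$ is the quotient of
\[
F_h*\gen{x_1}*\dots*\gen{x_c}*W(w_1)*\dots*W(w_b)
\]
by the single relation $x_1\cdots x_c\,e_1\cdots e_b\,\Pi=1$. Here $x_i$ has the order of the $i$-th cone point, $e_i$ is the generator $e$ of $W(w_i)$, and $\Pi$ is a product of commutators or squares in the free group $F_h$. Each $w_i$ may be read starting from any mirror.

Say that two mirrors lie in the same \emph{block} if they are joined along the boundary through corners of odd order.

\begin{lemma}\label{homology}
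Suppose $\cO$ is compact. Reflections in different blocks are not conjugate, and
\[
r\ge\rho_2:=1-\chi+\#\{\text{cone points of even order}\}+\#\{\text{blocks}\}.
\]
If $r<\rho$, then either some cone point has odd order, or some boundary word $w$ has at least two letters and more than $\sigma(w)$ odd letters.
\end{lemma}

\begin{proof}
The presentation shows that $\operatorname{Hom}(G,\Z/2)$ has dimension $\rho_2$, and that the values on the blocks can be prescribed freely. A circle with word $w$ contributes $0$ to $\rho-\rho_2$ if $|w|\le1$. Otherwise it contributes at most the number of odd letters of $w$ minus $\sigma(w)$.
\end{proof}

\section{Small generating sets}

In this section we prove the upper bounds in Theorem~\ref{main}, and deal with the non-cocompact case.

\subsection{Chains and cycles of dihedral groups}

\begin{lemma}\label{mu}
Let $w$ be a word.
\begin{enumerate}
\item If $w$ is linear, then $\mu(w)\ge|w|/2$, with equality only if $w$ is a concatenation of pairs.
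\item If $w$ is cyclic, then $\mu(w)\ge(|w|+1)/2$, with equality only if deleting some letter leaves a concatenation of pairs.
\item If $u$ is a linear subword of $w$ that omits at least one letter, then $\mu(w)\ge\mu(u)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every shortcut has at least two letters, and a shortcut with two letters is a pair. This gives (1) and (2). For (3), at most $|w|-|u|$ members of a packing of $w$ fail to lie in $u$.
\end{proof}

\begin{proposition}\label{words}
For every linear or cyclic word $w$, the group $W(w)$ has rank $\mu(w)+1$.
\end{proposition}

The lower bound is proved in Section~\ref{sec:folds}. The upper bound rests on the next lemma, which is the mechanism behind Weidmann's examples in \cite[\S3]{CW}.

\begin{lemma}\label{doubling}
Let $t_0,\dots,t_a$ be involutions in a group such that each $t_{i-1}t_i$ has odd order. Let $z$ have order $2^a$ and be inverted by $t_a$. Then $\gen{t_0,\dots,t_a,z}$ is generated by $t_0$ and $a$ further elements.
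\end{lemma}

\begin{proof}
Choose $g_i\in\gen{t_0,\dots,t_i}$ with $g_it_0g_i^{-1}=t_i$. Replacing $z$ by $g_a^{-1}zg_a$, we may assume that $t_0$ inverts $z$. Put $z_i=z^{2^{a-i}}$ and $H_i=\gen{t_0,\dots,t_i,z_i}$, so $H_0=\gen{t_0}$. The element $z_i^{-1}t_0z_i=t_0z_{i-1}$ lies in $H_{i-1}$, and $g_iz_i$ conjugates it to $t_i$. Hence $\gen{H_{i-1},g_iz_i}$ contains $t_i$, then $g_i$, and then $z_i$. It therefore equals $H_i$.
\end{proof}

\begin{proof}[Proof of the upper bound in Proposition~\ref{words}]
First let $w$ be a shortcut with $j$ letters. Whenever $m_i$ is expanded to $2^a,q$, insert between $s_{i-1}$ and $s_i$ the reflection $s'$ for which $s_{i-1}s'$ and $s's_i$ are the $2$-part and the odd part of $s_{i-1}s_i$. Starting from $s_0$, Lemma~\ref{doubling} produces all these reflections at the cost of one generator for each odd letter of the expansion. There are $j-1$ such letters. So $s_1,\dots,s_j$ are produced from $s_0$ using $j-1$ further generators.

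Now let $w$ be linear, and take a largest packing. Since no two heads are adjacent, no reflection is produced by two shortcuts. The reflection from which a shortcut starts can be produced only by a shortcut read in the same direction, so the dependence is not circular. Adding the reflections that are not produced, we obtain $|w|+1-\sigma(w)$ generators.

Finally, let $w$ be cyclic and nonempty. Number it so that a largest packing misses the last letter. By the linear case, $s_0,\dots,s_{|w|-1}$ lie in a subgroup with $\mu(w)$ generators. These generators and $e$ generate $W(w)$. If $w$ is empty, take $s_0$ and $e$.
\end{proof}

\begin{corollary}\label{noncompact}
If $\cO$ is not compact, then $r=\rho$.
\end{corollary}

\begin{proof}
Cut $\cO$ along finitely many disjoint properly embedded lines that miss the mirrors and cone points, so that each piece is a collar of a boundary component or a disc with at most one cone point. This splits $G$ as a graph of groups with trivial edge groups. If $l$ boundary components are lines, then $\chi=V_0+c+l-E$. Now apply \eqref{eq:grushko} and Proposition~\ref{words}, noting that a line with word $w$ has $|w|+1$ mirrors.
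\end{proof}

\subsection{Cocompact groups}
From here until the end of Section~\ref{sec:count}, $\cO$ is compact.

\begin{proposition}\label{upper}
We have $r\le\rho$. In cases \textup{(E1)} and \textup{(E2)}, $r=\rho-1$. In case \textup{(E3)}, $r\le\rho-1$.
\end{proposition}

\begin{proof}
Each $W(w_i)$ is generated by $e_i$ and $\mu(w_i)$ further elements, and the defining relation of $G$ eliminates $e_b$. Hence $r\le\rho$.

In cases (E1) and (E2) we have $\rho_2=\rho-1$, so only upper bounds remain. Suppose that $U$ is a free product of $j$ groups and that $\epsilon\colon U\to\Z/2$ is onto on each factor. Then $\ker\epsilon$ is the free product of $F_{j-1}$ and the kernels in the factors. If $G$ is a quotient of $U$ by a relator outside $\ker\epsilon$, then $\ker\epsilon$ maps onto $G$.

In case (E1), let $x_c$ have odd order $q$. Take for $U$ the free product of $\gen{x_1},\dots,\gen{x_{c-1}}$ and the $b$ groups $W(w_i)\cong\Z/2\times\Z$. The relator is $(x_1\cdots x_{c-1}e_1\cdots e_b)^q$. Let $\epsilon$ be nonzero on the $x_i$ and the reflections, and choose $\epsilon(e_b)$ so that $\epsilon$ is nonzero on the relator. Then $\ker\epsilon$ is free of rank $c+2b-2=\rho-1$.

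In case (E2), let $w_b=(2,q)$ and eliminate $e_b$. Take for $U$ the free product of the $\gen{x_i}$, the $W(w_i)$ with $i<b$, and the subgroup $\gen{s_0,s_1}$ of order $4$ in $W(w_b)$. The relator is $(s_1e_b^{-1}s_0e_b)^q$. Let $\epsilon$ vanish on $s_0$ and be nonzero on $s_1$, on the $x_i$ and on the reflections of the other circles. Then $\ker\epsilon$ has rank $c+2b-1=\rho-1$.

In case (E3), $G$ is the quotient of $U=W(3,\dots,3)=\gen{s_0,\dots,s_{k-1}}$ by $(s_{k-1}s_0)^m$. Map the $s_i$ to transpositions in $S_3$ so that cyclically consecutive generators have distinct images, and let $K\le U$ be the stabiliser of a point. The relator maps to a $3$-cycle, so $K$ maps onto $G$. The group $U$ is a path of $k-1$ dihedral groups, each mapping isomorphically to $S_3$. The induced splitting of $K$ has one vertex group of order $2$ over each vertex, and edge groups of orders $1$ and $2$ over each edge. Thus $K\cong\Z/2*F_{k-2}$, which has rank $k-1=\rho-1$.
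\end{proof}

\section{Minimal networks}\label{sec:networks}

In this section we replace a smallest generating set of $G$ by a tree immersed in $\Hyp$, and study its self-intersections.

\subsection{Networks}

\begin{definition}
A \emph{network} consists of a group $V$ of rank at most $r$, an action of $V$ on a tree $T$ with finite quotient $\Gamma$, an epimorphism $\phi\colon V\to G$, and an equivariant map $f\colon T\to\Hyp$ that is geodesic or constant on each edge. An edge is \emph{free} if its stabiliser lies in $\ker\phi$. The \emph{length} of the network is the sum of the lengths of the images of the free edges, taking one edge from each orbit. A network is \emph{minimal} if it minimises the first Betti number of $\Gamma$ and, subject to this, the length.
\end{definition}

Networks exist, since we may take $V=F_r$. To \emph{tidy} a network, we perform three operations.
\begin{enumerate}
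\item[(T1)] Collapse the edges on which $f$ is constant.
\item[(T2)] Divide $V$ and $T$ by the subgroup generated by those elements of $\ker\phi$ that fix a vertex. The quotient of a tree by a group generated by elliptic elements is a tree.
\item[(T3)] Pass to the minimal invariant subtree.
\end{enumerate}
None of these increases the Betti number or the length. In a tidy network $T$ has no leaves and $\phi$ is injective on each vertex stabiliser $V_v$, so $V$ is virtually free. An edge that is not free is then fixed by a single reflection, and we call it a \emph{mirror edge}.

\begin{lemma}\label{exists}
There is a tidy minimal network for which $f$ is a locally injective simplicial map to a $G$-invariant locally finite geodesic graph $X\subset\Hyp$ containing the axes of all reflections in $G$.
\end{lemma}

\begin{proof}
Take a sequence of tidy networks with the least Betti number whose lengths tend to the infimum. Erase each vertex of valence $2$ whose edges are not interchanged by its stabiliser, and straighten $f$. A free subgroup of index $j$ in $V$ acts freely on $T$ and has rank at most $1+j(r-1)$. Computing its Euler characteristic gives
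\[
\sum_{v\in\Gamma}\frac{\deg_T(v)-2}{|V_v|}\le2(r-1).
\]
The orders $|V_v|$ are bounded in terms of $G$. Every edge meets a vertex of valence at least $3$, since otherwise $T$ is a line and $G$ is virtually cyclic. Hence the number of edges of $\Gamma$ is bounded.

Since $G$ is cocompact, we can pass to a subsequence and choose representatives $v_1,\dots,v_l$ of the vertex orbits whose images converge, say to $z_1,\dots,z_l$. By discreteness, $\phi(V_{v_i})$ eventually fixes $z_i$. We may then redefine $f$ equivariantly so that $f(v_i)=z_i$, which changes the lengths by amounts tending to $0$. Now each length is a sum of boundedly many distances between points of $Gz_1\cup\dots\cup Gz_l$. Only finitely many such sums lie below any bound, so the infimum is attained.

Tidy a minimal network, and let $X$ be the union of $f(T)$ and the axes of the reflections. Subdivide so that $G$ acts on $X$ without inversions and $f$ maps edges onto edges. Among the tidy minimal networks that map to $X$ in this way, choose one with the fewest orbits of edges. Suppose two edges at a vertex have the same image, and fold them together equivariantly as in \cite{BF}. This does not increase the Betti number. If either edge is free, then the length decreases. If both are mirror edges, then they lie in different orbits, so the number of orbits decreases. Both are impossible.
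\end{proof}

We fix such a network and enlarge it as follows. Whenever a direction at $f(v)$ is fixed by a reflection in $\phi(V_v)$ but is not the direction of an edge at $v$, we attach to $v$, equivariantly, an infinite ray of mirror edges running along $X$ in that direction. We keep the names $T$, $\Gamma$ and $f$. The map $f$ is still locally injective, and truncating the rays anywhere gives a minimal network.

A vertex of $\Gamma$ whose group contains a reflection now meets exactly two ends of mirror edges. So the mirror edges of $\Gamma$ form disjoint lines and circles, its \emph{mirror components}. Each has fundamental group $W(w)$ for a linear or cyclic word $w$ respectively.

\subsection{Bounding paths}
The edges at a vertex $v$ divide the directions at $f(v)$ into \emph{sectors}. A \emph{side} is an edge of $T$ together with one of the two sides of its image. The group $V$ acts freely on sides. An orbit of free edges carries two orbits of sides, and an orbit of mirror edges carries one.

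Starting from a side and repeatedly turning across the adjacent sector, in both directions, we trace a bi-infinite path $L$ with a distinguished \emph{inner} side. As in \cite{Mar}, we call $L$ a \emph{bounding path}. Each side belongs to exactly one bounding path. A \emph{loop} is a finite path in $T$ whose image runs once around a simple closed curve.

\begin{lemma}\label{bounding}
\begin{enumerate}
\item Every sector has angle at most $\pi$.
\item The stabiliser of a bounding path $L$ is trivial or is generated by a translation $\tau$ of $L$, and $\phi(\tau)$ preserves orientation. Two sides of $L$ in the same $V$-orbit differ by an element of this stabiliser.
\item Some bounding path contains a loop.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $V_v\neq1$, then the directions of the edges at $v$ are invariant under a nontrivial rotation or include two opposite directions. If $V_v=1$ and some sector exceeds $\pi$, then the edges at $v$ are free and point into an open half-plane. Moving $f(v)$ slightly into this half-plane, equivariantly, decreases the length.

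(2) The stabiliser acts freely on the edges of $L$. An element reversing $L$ would be a reflection bisecting a sector, but the axis of a reflection in $V_v$ is occupied by edges. A translation of $L$ preserves both the direction and the side, and hence the orientation. The last claim holds because a side determines its bounding path.

(3) The group $G$ is not virtually free, so $\ker\phi\ne1$. Hence $f$ is not injective, and $T$ contains a loop. Choose a loop $\gamma$ for which the enclosed disc $Q$ is minimal under inclusion; this is possible because $X$ is locally finite. Suppose that an edge at an interior vertex of $\gamma$ points into the interior of $Q$. As $T$ has no leaves, we can continue this edge without backtracking until its image first meets itself or $\partial Q$. The resulting path, together with part of $\gamma$ if necessary, contains a loop enclosing a smaller disc. So there is no such edge, and $\gamma$ lies on a bounding path.
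\end{proof}

If $L$ has stabiliser $\gen\tau\neq1$, then a \emph{period} of $L$ is a segment $[p,\tau p]$ with $p\in L$.

\subsection{Loops and replacements}
The first case of the next lemma is a move of the kind introduced in \cite{AO}.

\begin{lemma}\label{replace}
Let $\gamma$ be an edge path that is either a loop, or a period of a bounding path $L$ for which $\phi(\tau)$ fixes a point of $\Hyp$. No orbit of free edges meets $\gamma$ in exactly one edge.
\end{lemma}

\begin{proof}
Let $\gamma=[p,q]$, and suppose that $Ve$ is such an orbit. If $\gamma$ is a loop, attach to $T$ an edge from $p$ to $q$ and a $2$-cell bounded by this edge and $\gamma$, together with their translates in free orbits. If $\gamma$ is a period, attach a cone along each translate of $L$. Give the cone on $L$ a vertex at its apex and an edge from the apex to each $\tau^ip$.

In both cases we obtain a contractible $V$-complex. Each $2$-cell contains exactly one edge of $Ve$, and each edge of $Ve$ lies in exactly one $2$-cell. Collapsing the $2$-cells through these edges leaves a tree. In the first case, map the new edge to $f(p)$; the Betti number is unchanged and the length decreases. In the second case, map the apex to a fixed point of $\phi(\tau)$; the Betti number decreases. Each contradicts minimality.
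\end{proof}

The first step of the next proof is a form of Brouwer's translation lemma; compare \cite[\S3.2]{Mar}.

\begin{lemma}\label{cone}
Let $L$ be a bounding path with stabiliser $\gen\tau\ne1$. Suppose that $f$ is injective on every period of $L$, but not on $L$. Then $\phi(\tau)$ is a rotation. Moreover, $L/\gen\tau$ bounds on its inner side a hyperbolic disc $Q$ with one interior cone point, and $f$ induces a map $Q\to\cO$ that is a local isometry of orbifolds away from this point.
\end{lemma}

\begin{proof}
Put $g=\phi(\tau)$. By hypothesis, $g$ fixes no point of $f(L)$. If $g$ has a fixed point, let $Y$ be the universal cover of the complement of this point; otherwise let $Y=\Hyp$. Lift $f|_L$ to $\lambda\colon\R\to Y$ and $g$ to $\tilde g$, so that $\lambda(t+1)=\tilde g\lambda(t)$. Identify $Y$ topologically with $\R^2$ so that $\tilde g$ is a translation to the right.

We claim that $\lambda$ is injective. If its height is constant, then this follows from local injectivity. Otherwise choose $t_0<t_1<t_0+1$ such that the height is greatest at $t_0$ and least at $t_1$, and put $t_{i+2}=t_i+1$ for $i\in\Z$. Extend $\lambda[t_i,t_{i+1}]$ to a properly embedded line $L_i$ by adding an upward ray at its top end and a downward ray at its bottom end. Since $\lambda$ is injective on $[t_i,t_{i+2}]$, the lines $L_i$ and $L_{i+1}$ share one ray and are otherwise disjoint. The other ray of $L_{i+1}$ is the image under $\tilde g$ of the other ray of $L_i$, so $L_{i+1}\smallsetminus L_i$ lies to the right of $L_i$. Hence the right sides of these lines are nested, and $\lambda(t_{i+1},\infty)$ lies strictly to the right of $L_i$. This proves the claim.

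As $f|_L$ is not injective, $g$ is a rotation. Thus $Y/\gen{\tilde g}$ is a hyperbolic cone with its apex removed, in which $L/\gen\tau$ is a simple closed curve around the apex. Let $Q$ be the disc that it bounds. At a point of $\partial Q$ farthest from the apex, the angle outside $Q$ exceeds $\pi$. By Lemma~\ref{bounding}(1), $Q$ lies on the inner side.
\end{proof}

\section{Almost covers}

\begin{definition}
An \emph{almost cover} of $\cO$ is a compact connected surface $\Sigma$ with a point $x$ and a continuous map $\Sigma\to\cO$, satisfying the following conditions. The complement of $x$ is a hyperbolic orbifold whose boundary consists of mirrors, and on it the map is a local isometry of orbifolds. A neighbourhood of $x$ is a hyperbolic cone or sector of some angle $\theta>0$.
\end{definition}

Over the complement of the image of $x$, this is an orbifold covering of some degree $d$. Let $H\le G$ be the image of the orbifold fundamental group of $\Sigma\smallsetminus\{x\}$. We call $x$ \emph{unbranched} if, for some integer $j$, either $x$ is interior and $\theta=2\pi/j$, or $x\in\partial\Sigma$ and $\theta=\pi/j$. In this case $\Sigma\to\cO$ is an orbifold covering, so $[G:H]=d$.

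We never count $x$ as a cone point or corner of $\Sigma$. Let $c(\Sigma)$ be the number of cone points, and let $\chi(\Sigma)$ be the Euler characteristic of the underlying surface. A boundary circle not containing $x$ has a cyclic word. If $x\in\partial\Sigma$, then the circle through $x$, cut at $x$, has a linear word $u$.

An \emph{extension} of $u$ is a linear or cyclic word $u^*$ containing $u$ as a subword. The cyclic word with exactly the letters of $u$ is allowed; we call it the \emph{closure} of $u$, and regard it as different from $u$. There is a natural homomorphism $W(u)\to W(u^*)$.

\begin{proposition}\label{cover}
There is an almost cover $\Sigma$ of $\cO$, together with an extension $u^*$ of $u$ if $x\in\partial\Sigma$, with the following properties.
\begin{enumerate}
\item For each boundary circle $C$, put $\mu_C=\mu(u^*)$ if $x\in C$, and otherwise let $\mu_C$ be the value of $\mu$ on the word of $C$. Then
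\[
r\ge R:=2-\chi(\Sigma)+c(\Sigma)+\sum_C\mu_C .
\]
\item The homomorphism $W(u)\to H$ given by the mirrors of the circle through $x$ extends to a homomorphism $W(u^*)\to G$.
\item If $r=R$, then $G$ is generated by $H$ and the image of $W(u^*)$. In particular, if $r=R$ and either $x$ is interior or $u^*=u$, then $H=G$.
\end{enumerate}
\end{proposition}

\begin{proof}
Call a subpath of a bounding path \emph{short} if its inner sides lie in distinct $V$-orbits. We first choose a short path $\gamma$, a disc $Q$ on its inner side, and a point $z\in Q$.

Suppose that some short path $\gamma$ is a loop. Let $Q$ be the polygon that it encloses, and let $z$ be the image of its endpoints. A compact hyperbolic polygon has at least three angles less than $\pi$, and so has one away from $z$. By Lemma~\ref{bounding}(1), $Q$ is on the inner side of $\gamma$.

Suppose instead that no short path is a loop. By Lemma~\ref{bounding}, some bounding path $L$ contains a loop, and $L$ has nontrivial stabiliser because this loop is not short. Periods starting at vertices are short, so the simplicial immersion $f$ is injective on every period. Let $\gamma$ be a period starting at a vertex, let $Q$ be given by Lemma~\ref{cone}, and let $z$ be its cone point.

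By Lemma~\ref{replace}, each orbit of free edges that meets $\gamma$ does so exactly twice, once with each of its orbits of sides. Glue the two corresponding edges of $Q$ using the element of $V$ that carries one to the other. This gives a compact surface $\Sigma$ whose boundary consists of the mirror edges of $\gamma$. Let $x$ be the image of $z$. The map $Q\to\cO$ descends to $\Sigma$, and is a local isometry of orbifolds away from $x$ and the vertices.

Let $v$ be a vertex of $\gamma$. Modulo $V_v$, the sectors at $v$ form a cycle, or an interval ending in two mirror edges. Each corner of $Q$ other than $z$ is a sector, and no orbit of sectors occurs twice because $\gamma$ is short. Crossing a glued edge leads from one sector to the next, unless it leads to $z$. Hence each vertex of $\Sigma$ other than $x$ is made of all the sectors at some $v$, taken modulo $V_v$. It is an orbifold point with local group $V_v$, and no other vertex of $\Sigma$ comes from the orbit of $v$. Thus $\Sigma$ is an almost cover.

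Let $\Gamma^\circ$ be the image of $\partial Q$ in $\Sigma$. If $x\in\partial\Sigma$, then split $x$ into two vertices, one on each side of the corner $z$, and give each the group of the mirror edge that it meets. If $x$ is an interior vertex, give it the trivial group. Give all other vertices and edges their groups in $\Gamma$. We obtain a morphism of graphs of groups $\Gamma^\circ\to\Gamma$ that is injective on edges. A small isotopy, leaving $x$ on the side of the corner $z$, moves $\Gamma^\circ$ into $\Sigma\smallsetminus\{x\}$. So the image of $\pi_1(\Gamma^\circ)\to V\to G$ lies in $H$.

Each boundary circle of $\Sigma$ not containing $x$ is a whole mirror component of $\Gamma$. If $x\in\partial\Sigma$, then the circle through $x$ becomes a path in $\Gamma^\circ$, which lies in one further mirror component. The word $u^*$ of this component is an extension of $u$, and $\phi$ provides the homomorphism in (2).

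Now collapse each mirror component of $\Gamma^\circ$ and of $\Gamma$ to a vertex. Both become graphs of groups with trivial edge groups, and the first is a subgraph of the second. Their vertex groups agree except possibly at the vertex containing $x$. Hence, for some groups $A$ and $B$,
\[
\pi_1(\Gamma^\circ)=A*W(u),\qquad V=A*W(u^*)*B,
\]
where the factors $W(u)$ and $W(u^*)$ are omitted if $x$ is interior.

Let $\Gamma^\circ$ have $E$ free edges and $V_0$ vertices with trivial group. The boundary circles contribute nothing to $\chi(\Sigma)$, so $\chi(\Sigma)=V_0+c(\Sigma)-E+1$. By \eqref{eq:grushko} and Proposition~\ref{words}, $A*W(u^*)$ has rank $R$. Therefore $r\ge\rank V=R+\rank B$. This proves (1). If $r=R$, then $B=1$, which proves (3).
\end{proof}

\section{The lower bound}\label{sec:count}

In this section we prove the following statement, which completes the proof of Theorem~\ref{main}.

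\begin{proposition}\label{lower}
Suppose that $r<\rho$ and that $\cO$ is not of type \textup{(E1)} or \textup{(E2)}. Then $\cO$ is of type \textup{(E3)} and $r=\rho-1$.
\end{proposition}

We assume these hypotheses until the proposition is proved. Since $G$ is not cyclic, $\rho\ge3$. Take $\Sigma$ from Proposition~\ref{cover}, and put $\Delta=R-\rho$. Then $\Delta\le-1$. If $\Delta=-1$, then $r=R$, so Proposition~\ref{cover}(3) applies.

\subsection{A Riemann--Hurwitz formula}
Give each point $y$ of $\cO$ or $\Sigma$ the weight $\omega(y)=1$ if it is interior, and $\omega(y)=1/2$ otherwise. The \emph{local degree} of a point of $\Sigma$ is its angle divided by the angle of its image. The local degrees in each fibre are positive integers with sum $d$. An interior point lying over the boundary has even local degree, so $d$ is even if $\partial\Sigma=\varnothing$. Let $\ell$ be the local degree of $x$.

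Let $y$ be a special point of $\cO$. A non-special point $y'\ne x$ over $y$ has local degree $m(y)\omega(y')/\omega(y)$. Write the sum of these local degrees as $m(y)N(y)$. Then $N(y)$ is an integer, which is even if $y$ is a corner and $\partial\Sigma=\varnothing$. Also
\begin{equation}\label{eq:fibre}
m(y)N(y)\le d,\qquad\text{and}\qquad m(y)N(y)\le d-\ell\ \text{ if $x$ lies over $y$}.
\end{equation}

Put $\zeta=0$ if $x$ lies over a special point, and $\zeta=\theta/2\pi$ otherwise. If $\zeta\neq0$, then $\zeta\ge1/2$, and in fact $\zeta\ge1$ if $x$ is interior or branched.

For a boundary circle $C$ of $\Sigma$ with $k_C$ corners, put $s_C=\mu_C-k_C/2$. By Lemma~\ref{mu}, either $s_C\ge1/2$, or else $s_C=0$, $x\in C$, and $u^*=u$ is a concatenation of pairs. Define
\[
\eta=1-\omega(x)+\zeta+\sum_Cs_C,\qquad \delta(y)=\omega(y)\bigl(d-N(y)\bigr)-1 .
\]
Note that $\eta\ge\zeta$, and that $\eta\ge\zeta+1/2$ if $\partial\Sigma\ne\varnothing$. Finally, let $\cA=-\chi+\sum_y\omega(y)(1-1/m(y))$, so $\cO$ has area $2\pi\cA$. Sums over $y$ run over the special points of $\cO$.

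\begin{lemma}
We have
\begin{align}
\Delta&=\eta-(d-1)\chi+\sum_y\delta(y)+\sigma-b_0,\label{eq:delta}\\
R&>1+d\cA+\eta-\zeta.\label{eq:area}
\end{align}
\end{lemma}

\begin{proof}
Remove from $\cO$ its special points and the image of $x$, and remove their preimages from $\Sigma$. In each case the orbifold Euler characteristic of what remains is the Euler characteristic of the surface minus the total weight removed. The non-special points other than $x$ over a special point $y$ have total weight $\omega(y)N(y)$. Since the orbifold Euler characteristic is multiplicative,
\[
\chi(\Sigma)-c(\Sigma)-\sum_C\frac{k_C}2-\omega(x)=d\chi-\sum_y\omega(y)\bigl(d-N(y)\bigr)-\zeta .
\]
Hence $R=1+\eta-d\chi+\sum_y\omega(y)(d-N(y))$. Subtracting \eqref{eq:rho} gives \eqref{eq:delta}. Inequality \eqref{eq:area} follows because $\zeta+\sum_y\omega(y)(d/m(y)-N(y))>0$ by \eqref{eq:fibre}.
\end{proof}

\subsection{Degrees one and two}

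\begin{lemma}\label{d1}
The degree $d$ is not $1$.
\end{lemma}

\begin{proof}
Suppose that $\Sigma=\cO$. If $x$ is interior, then $c(\Sigma)\ge c-1$, so $R\ge\rho$. Hence $x$ lies on a circle with word $w$. We show that $\mu(u^*)\ge\mu(w)-1$, which again gives $R\ge\rho$.

If $w$ is nonempty, then $u$ contains a linear word obtained by deleting one letter of $w$, and every packing of that word is a packing of $w$. By Lemma~\ref{mu}(3), $\mu(u)\ge\mu(w)-1$; this also holds if $w$ is empty. By the same lemma we are done unless $u^*$ is the closure of $u$. If $x$ is not a corner of $\cO$, then this closure is $w$.

So let $x$ be a corner of $\cO$; it suffices to show that $\sigma(w)\ge\sigma(u^*)$. If $x$ has odd order, then this holds because inserting an odd letter inside a shortcut gives a shortcut. Suppose $x$ has even order. By Proposition~\ref{cover}(2), the reflections in the two mirrors at $x$ are conjugate. By Lemma~\ref{homology} all letters of $u$ are odd, so $\sigma(u^*)=0$.
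\end{proof}

\begin{lemma}\label{d2}
The degree $d$ is not $2$.
\end{lemma}

\begin{proof}
Suppose $d=2$. Call a point of $\partial\Sigma$ of local degree $2$ a \emph{turning point}. The map $\partial\Sigma\to\partial\cO$ reverses direction exactly at these points, and each is the only point in its fibre. So a circle with a turning point has exactly two, and runs forwards and backwards along an arc of $\partial\cO$.

Let $n_C$ be the number of non-special turning points on $C$ other than $x$. These points correspond to the corners $y$ with $N(y)=1$, which have order $2$. Put $t_C=s_C-n_C/2$ if $x\notin C$, and $t_C=s_C-n_C/2+1/2+\zeta$ if $x\in C$. Then \eqref{eq:delta} becomes
\[
\Delta=h-2+b_++\sigma+\sum_{\text{cone points}}(1-N(y))+\sum_Ct_C,
\]
with a further term $\zeta$ if $x$ is interior.

Each $t_C$ is non-negative. This is clear if $n_C\le1$, so let $n_C=2$. If $x\notin C$, then $k_C$ is even, so $s_C\ge1$. If $x\in C$, then either $\zeta\ge1/2$, or $k_C$ is odd and $s_C\ge1/2$.

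By Lemma~\ref{homology}, $\cO$ has a corner or a cone point of odd order. As $\Delta\le-1$ and $\cO$ is not of type (E1), we conclude that $\Delta=-1$, $h=0$, $b_+=1$ and $\sigma=0$. Moreover, all cone points have order $2$, all $t_C$ vanish, and $\zeta=0$ if $x$ is interior.

Suppose that $x$ is branched, so $\ell=2$. An interior point of local degree $2$ over a corner or over a cone point of order $2$ is unbranched. Hence $x$ is a turning point on some circle $C$, and $t_C=0$ gives $n_C=1$ and $s_C=\zeta=0$. So $C$ covers an arc with word $(q,w,2)$, where $x$ lies over $q$, and $q$ is odd since $x$ is branched. The word $u$ is $w$ followed by its reverse, and is a concatenation of pairs. If $w$ is nonempty, then it begins with a pair, contradicting $\sigma=0$. So $(q,2)$ is a subword of the boundary word. Since $\sigma=0$, there is no further letter, and $\cO$ is of type (E2). This is a contradiction.

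Thus $x$ is unbranched and $[G:H]=2$. By Proposition~\ref{cover}(3), $x$ lies on a circle $C$ and $u^*\ne u$. Now $t_C=0$ gives $s_C=1/2$, $n_C=2$ and $\zeta=0$. So $C$ covers an arc with word $(2,w,2)$, the point $x$ lies over a letter of $w$, and $u$ has two copies of each letter of $w$ except that one copy is replaced by $x$. By Lemma~\ref{mu}, either $u^*$ is a linear concatenation of pairs with $|u^*|=|u|+1$, or $u^*$ is the closure of $u$ and all but one of its letters lie in pairs. In both cases at most one letter of $w$ is neither odd nor $2$. If $w$ had an odd letter, then $(2,w,2)$ would contain a pair, contradicting $\sigma=0$. So all letters of $u$ are even.

The two mirrors at the image of $x$ therefore lie in different blocks. By Lemma~\ref{homology} and Proposition~\ref{cover}(2), $u^*$ is not the closure of $u$. Hence $u=(2)$ and $u^*$ is a pair. The additional generator of $W(u^*)$ is conjugate to a generator of $W(u)$, so its image lies in the normal subgroup $H$. This contradicts Proposition~\ref{cover}(3).
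\end{proof}

\subsection{Higher degrees}
We now have $d\ge3$. By \eqref{eq:fibre}, $\delta(y)\ge1$ for each cone point and $\delta(y)\ge0$ for each corner.

\begin{lemma}\label{disc}
The surface underlying $\cO$ is a disc.
\end{lemma}

\begin{proof}
Otherwise $h+b\ge2$, and \eqref{eq:delta} gives
\[
-1\ge\Delta\ge(2h+b-4)+(b_++c)+\eta+\sum_{\text{corners}}\delta(y).
\]
By Lemma~\ref{homology}, $\cO$ has a special point of odd order, so $b_++c\ge1$. Hence $\cO$ is an annulus, $b_++c=1$, $\eta=0$, and $\delta(y)=0$ for every corner. Since $\cO$ is not of type (E1), it has a corner $y$ of odd order. Since $\eta=0$, the boundary of $\Sigma$ is empty and $d\ge4$. But then $\delta(y)\ge d/3-1>0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{lower}]
By Lemmas~\ref{d1}--\ref{disc}, $d\ge3$ and $\cO$ is a disc. Put $\Theta=\sum_y\delta(y)+\sigma-b_0$. By \eqref{eq:delta},
\begin{equation}\label{eq:disc}
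\eta+\Theta=d-1+\Delta\le d-2 .
\end{equation}
Since $\cO$ is hyperbolic and is not of type (E1) or (E2), Lemma~\ref{homology} shows that one of the following holds.
\begin{enumerate}
\item[(D1)] There are no corners, and at least two cone points have order at least $3$.
\item[(D2)] There is a corner, and a cone point of order at least $3$.
\item[(D3)] There is a cone point and exactly two corners, both of order at least $3$.
\item[(D4)] $\sigma=0$, $k\ge3$, and some corner has odd order. In this case no corner of order $2$ is adjacent to one of odd order, so at least three corners have order at least $3$.
\item[(D5)] $\sigma\ge1$, and at least two corners have odd order.
\end{enumerate}

\emph{Degree $3$.} As $d$ is odd, $\eta\ge\zeta+1/2$. A cone point would give $\Theta\ge1$, so $\cO$ is a polygon satisfying (D4). Moreover $\Delta=-1$ and $\eta+\sum_y\delta(y)=1$. Here $\delta(y)=(1-N(y))/2$, and $N(y)=1$ only if $m(y)\le3$. By (D4), if every corner has order $2$ or odd order, then none has order $2$.

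Suppose $x$ is unbranched. Then $H\ne G$, so $x\in\partial\Sigma$ and $u^*\ne u$. Hence $\eta\ge1+\zeta$. It follows that $\zeta=0$ and that every corner has $N(y)=1$, and so has order $3$. This contradicts \eqref{eq:fibre} at the image of $x$.

So $x$ is branched. Since $\zeta\le1/2$, it lies over a corner $y_0$, of order $m$ say. An interior point over $y_0$ has local degree $2$ and is unbranched, so $x\in\partial\Sigma$ and $\ell\in\{2,3\}$. Thus $N(y_0)=0$, $\eta=1/2$, and $N(y)=1$ for all other corners. It follows that $\partial\Sigma$ is connected and $u$ is a concatenation of pairs. If $\ell=2$, then $m$ is odd, the other corners have order $3$, and $u=(m)$, which is impossible. So $\ell=3$ and $3\nmid m$. Now $u$ consists of one letter $2$ for each corner $y\ne y_0$ of order $2$, so there is no such corner. Hence $\cO$ is of type (E3), and $r=R=\rho-1$.

\emph{Degrees $4$ and $5$.} Inequality \eqref{eq:fibre} gives the following lower bounds for $\delta(y)$, and hence for $\Theta$.
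\[
\begin{array}{c|cc|cc|ccccc}
&\multicolumn{2}{c|}{\text{corner}}&\multicolumn{2}{c|}{\text{cone point}}&\multicolumn{5}{c}{\Theta}\\
d&m=2&m\ge3&m=2&m\ge3&\text{(D1)}&\text{(D2)}&\text{(D3)}&\text{(D4)}&\text{(D5)}\\\hline
4&0&1/2&1&2&3&2&2&3/2&2\\
5&1/2&1&2&3&5&3&4&3&3
\end{array}
\]
If $d=5$, then $\eta\ge1/2$, contradicting \eqref{eq:disc}. Let $d=4$. If $\partial\Sigma\neq\varnothing$, then \eqref{eq:disc} forces (D4), with $\Theta=3/2$ and $\eta=1/2$. If $\partial\Sigma=\varnothing$, then each corner of order at least $3$ has $N(y)=0$ by parity, so $\delta(y)=1$; now \eqref{eq:disc} forces (D2), with $\Theta=2$ and $\eta=0$.

In both cases $\Delta=-1$, $\zeta=0$, and either $x$ is interior or $u^*=u$. So $H=G$. Also every special point attains its bound in the table, so $m(y)N(y)\ge3$. By \eqref{eq:fibre}, $\ell=1$. Thus $x$ is unbranched and $[G:H]=4$, a contradiction.

\emph{Degree at least $6$.} By \eqref{eq:area}, $6\cA<\rho-2$. This is equivalent to
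\[
\sum_{\text{cone points}}\Bigl(5-\frac6{m(y)}\Bigr)+\sum_{\text{corners}}\Bigl(2-\frac3{m(y)}\Bigr)+\sigma-b_0<4 .
\]
A cone point contributes at least $2$, and at least $3$ if $m\ge3$. A corner contributes at least $1/2$, at least $1$ if $m\ge3$, and at least $5/4$ if $m\ge4$. This excludes (D1) and (D3), and also (D2) because $c+k\ge\rho\ge3$. In cases (D4) and (D5) it shows that there are no cone points.

Suppose $k\ge4$. In case (D5) the left side is at least $1+1+\frac12+\frac12+1=4$. In case (D4) it is at least $4$ if no corner has order $2$. If some corner has order $2$, then a maximal run of odd letters has two distinct neighbours, each at least $4$, so the left side is at least $1+\frac54+\frac54+\frac12=4$. Hence $\cO$ is a triangle, $\rho=3$, $r=2$, and all three orders are at least $3$.

This case is covered by \cite{KS}, but it is quick to finish directly. Suppose $\cO$ is not of type (E3). Then $\sum_y1/m(y)\le5/6$, so $\cA\ge1/12$. By \eqref{eq:area}, $R=2$, $\partial\Sigma=\varnothing$ and $d<12$. Thus $H=G$, the point $x$ is branched, and each $N(y)$ is $0$ or $2$. Equation \eqref{eq:delta} reads
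\[
\sum_yN(y)=d-2+2\zeta .
\]
If $\zeta\neq0$, then $\zeta\ge1$, whereas $\sum_yN(y)\le5d/6$. So $\zeta=0$ and $d\in\{6,8\}$. Since $x$ is branched and interior, $\ell$ is even and at least $4$, so by \eqref{eq:fibre} its image $y_0$ has $N(y_0)=0$. Therefore $d=6$ and the other two corners have order $3$. Then $3\mid m(y_0)$, so $\ell\neq6$. The fibre over $y_0$ thus consists of two interior points of local degrees $4$ and $2$.

The fundamental group of $\cO\smallsetminus\{y_0\}$ is $W(3,3)$, and $(s_0s_2)^2$ acts trivially on the six sheets. So the action factors through $S_4$, in which a point stabiliser has order $4$. This stabiliser does not map onto $S_3=W(3,3)/\langle\!\langle s_0s_2\rangle\!\rangle$, which is a quotient of $G$. This contradicts $H=G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} and Corollary~\ref{polygon}]
The theorem follows from Corollary~\ref{noncompact} and Propositions~\ref{upper} and~\ref{lower}. For a polygon, $\rho=k-\sigma$. A word $(3,\dots,3,m)$ with $3\nmid m$ has $\sigma\in\{0,1\}$, and in both cases the theorem gives rank $k-1$.
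\end{proof}

\section{Proof of Proposition~\ref{words}}\label{sec:folds}

It remains to show that $W=W(w)$ has rank at least $\mu(w)+1$. In this section $r=\rank W$ and $k=|w|$. The cases $k\le1$ are clear, so let $k\ge2$.

The group $W$ splits as a path or cycle of groups, with a dihedral group at each letter (a \emph{corner}) and a group $\gen{s_i}$ on each edge. A \emph{class} is a conjugacy class of reflections in one of these dihedral groups, so a corner has one class if its order is odd and two otherwise. Each edge joins two classes, and here we call the components of the resulting graph \emph{blocks}. A block consists of a maximal, possibly empty, run of odd letters and one class of each adjacent even letter. It is a path, unless $w$ is cyclic and has only odd letters.

Let $F_r$ map onto $W$. Choose an equivariant map, taking edges to edges, from a subdivided Cayley tree of $F_r$ to the Bass--Serre tree of $W$. We factor this map into folds \cite{BF}, applying (T2) after each fold. A fold identifies edges $[v,v_1]$ and $[v,v_2]$ with the same image. Let $s$ be the reflection fixing this image, and regard the stabilisers $A_1,A_2$ of $v_1,v_2$ as subgroups of one dihedral group. There are five types of fold.
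\begin{enumerate}
\item The edges are in different orbits, at least one is free, and $v_1,v_2$ are in different orbits. The new vertex group is $\gen{A_1,A_2}$.
\item As in (1), but $v_2=gv_1$. The new group is $\gen{A_1,g}$.
\item The edges are in one orbit, which changes from free to mirror. The new group is $\gen{A_1,s}$.
\item Both are mirror edges, and $v_1,v_2$ are in different orbits. The new group is $\gen{A_1,A_2}$, where $s\in A_1\cap A_2$.
\item Both are mirror edges, and $v_2=gv_1$. The new group is $\gen{A_1,g}$, where $s,g^{-1}sg\in A_1$.
\end{enumerate}
Each fold decreases the number of edge orbits plus the number of free edge orbits. So we reach a locally injective map. As $W$ acts minimally, this is an isomorphism onto the Bass--Serre tree with its $W$-action.

We attach counters to each orbit of vertices: one called $n$, and one called $n_\alpha$ for each class $\alpha$ of the corner beneath it. All start at $0$, and they are added when two orbits merge. They are then adjusted as follows, where $\alpha$ is the class of $s$.
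\[
\begin{array}{c|ccccc}
\text{type of fold}&1&2&3&4&5\\\hline
\text{change in }n&0&+1&+1&-1&0\\
\text{change in }n_\alpha&0&0&+1&-1&-1
\end{array}
\]
Finally, a block is \emph{born} at the first fold after which some vertex group contains a reflection from one of its classes. We choose one such class $\alpha$, say that the block is born at $\alpha$, and add $1$ to the counter $n_\alpha$ of that vertex.

At the end there is one orbit of vertices for each corner, and no free edges. Counting the lost free edges and vertices gives the first identity below. Counting the mirror edges of a block $B$ that is a path gives the second.
\begin{equation}\label{eq:counters}
\sum_{\text{corners}}(n-1)=r-1,\qquad\sum_{\alpha\in B}(n_\alpha-1)=0 .
\end{equation}

\begin{lemma}\label{local}
Consider the final counters at a corner of order $2^aq$, with $q$ odd. Then $n\ge1$, and $n\ge2$ if $q>1$. If $a=0$, then $n_\alpha\le n$. If $a\ge1$, then the two classes can be named $\alpha,\beta$ so that one of the following holds.
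\begin{enumerate}
\item[(i)] $n\ge2$, \ $n_\alpha,n_\beta\le n-1$, and $n_\alpha+n_\beta\le n$.
\item[(ii)] $n=1$, \ $n_\alpha\le1-a$, and $n_\beta\le0$.
\item[(iii)] $n_\alpha\le1-a$ and $n_\beta\le n$. The block of $\beta$ is born at $\beta$, later than the block of $\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a vertex group \emph{pure} if it contains reflections from exactly one class, and \emph{mixed} if it contains reflections from two. When $a\ge1$, a group containing a reflection is mixed if and only if $2^a$ divides the order of its rotation subgroup. In a fold of type 4, this order becomes the least common multiple of the two previous orders. In a fold of type 5 it at most doubles, since we may take $g$ to be a rotation, and then $g^2\in A_1$. In a fold of type 3, the block of $s$ has already been born. Induction on the folds now gives the following facts.
\begin{itemize}
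\item Always $n\ge0$, and $n\ge1$ for a nontrivial group. No fold decreases $n$.
\item A group with no reflection in $\alpha$ has $n_\alpha=0$. A pure group of class $\alpha$ has $n_\alpha\le n$.
\item If a group contains a reflection and has $n=1$, then its rotation subgroup has order $2^i$ for some $i$. If it is also pure of class $\alpha$, then $n_\alpha\le1-i$.
\end{itemize}
These prove all the claims except the trichotomy, so let $a\ge1$.

Consider a fold that creates a mixed group from groups that are not mixed. In type 1, the inputs are a pure group of class $\alpha$, say, and a pure group of class $\beta$ or a nontrivial rotation group. Allowing for a birth, $n_\alpha$ and $n_\beta$ are at most the values of $n$ for the respective inputs, so (i) holds. In types 2 and 3 the input is nontrivial and has, say, no reflection in $\beta$. Then $n\ge2$, $n_\alpha\le n-1$ and $n_\beta\le1$, so (i) holds. Type 4 cannot occur. In type 5 the input is pure of class $\alpha$, say, so $n_\alpha\le n-1$ and $n_\beta\le1$. If $n\ge2$, then (i) holds. If $n=1$, then $n_\alpha\le1-a$, and (ii) holds unless a birth occurs at $\beta$. In this last case call the fold \emph{critical}. There is at most one critical fold at our corner, because both blocks have been born after it.

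Define the \emph{slack} of a vertex group to be $(n-n_\alpha,\ n-n_\beta,\ n-n_\alpha-n_\beta)$. A group that is not mixed has non-negative slack. A newly created mixed group has slack at least $(a,0,a-1)$ if the fold is critical, and at least $(1,1,0)$ otherwise.

We claim that no entry of the slack of a mixed group decreases in a fold, provided that the other input, if there is one, does not descend from the critical fold. We argue by induction, so this other input has non-negative slack, which is at least $(1,1,0)$ if it is mixed. No birth can occur, and the claim is immediate for types 1, 2, 3 and 5. In type 4, suppose that $s\in\alpha$; the case $s\in\beta$ is symmetric. The first and third entries of the two slacks are added. The second entries are added and decreased by $1$. The other input is mixed or pure of class $\alpha$, so its second entry is at least $1$. This proves the claim.

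The final group descends from a newly created mixed group, which we take to come from the critical fold if there is one. If there is none, then the claim gives (i) when $n\ge2$. When $n=1$, the newly created group also had $n=1$, and the claim gives (ii). If there is a critical fold, then the final slack is at least $(a,0,a-1)$. This gives (iii) when $n_\beta=n$, and (i) or (ii) when $n_\beta<n$.
\end{proof}

\begin{proof}[Proof of the lower bound in Proposition~\ref{words}]
If all letters are odd, then \eqref{eq:counters} and Lemma~\ref{local} give $r\ge k+1$. So assume that every block is a path.

Fix one of the types (i)--(iii) for each even corner. Call a corner of type (ii) or (iii) an \emph{arrow}, pointing from the block of $\alpha$ into the block of $\beta$. Assign a value $\nu$ to each class and an excess $\varepsilon\ge0$ to each corner as follows.
\[
\begin{array}{c|ccccc}
&\text{odd}&\text{(i)}&\text{(ii)}&\text{(iii)},\ q=1&\text{(iii)},\ q>1\\\hline
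\nu_\alpha&1&0&-a&-a&-a\\
\nu_\beta&&0&-1&0&1\\
\varepsilon&n-2&n-2&0&n-1&n-2
\end{array}
\]
By Lemma~\ref{local}, the sum of $\max\{0,n_\alpha-1-\nu_\alpha\}$ over the classes of a corner is at most its excess. Define the \emph{deficit} of a block $B$ to be $\max\{0,-\sum_{\alpha\in B}\nu_\alpha\}$, and let $D$ be the total deficit. Let $P$ be the number of arrows whose order is a power of $2$. By \eqref{eq:counters}, $D\le\sum\varepsilon$ and
\[
r-1=k-P+\sum\varepsilon\ge k-(P-D).
\]
It therefore suffices to find a packing of size at least $P-D$.

From each of these $P$ arrows we trace a word backwards. Suppose the trace has reached an arrow of order $2^aq$ pointing out of a block $B$. If $B$ has no deficit, then one of two things happens.
\begin{itemize}
\item $B$ has at least $a$ odd letters. We add the nearest $a$ of them and stop. Read along the arrows, the completed trace is a shortcut.
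\item $B$ has exactly $a-1$ odd letters, and its other end is an arrow of type (iii) with $q>1$ pointing into $B$. We add these letters and this arrow, and continue.
\end{itemize}
The blocks that a trace meets are born successively earlier, so it ends without meeting itself. If $B$ has a deficit, then we abandon the trace, with one exception. If two traces reach $B$ through arrows with exponents $a$ and $a'$, and $B$ has deficit $1$, then $B$ has $a+a'-1\ge a$ odd letters, and we complete the first trace. Thus the number of traces abandoned at $B$ is at most its deficit.

The completed traces are disjoint. Indeed, each arrow lies on at most one trace, since following arrows forwards recovers the head. Also, if two traces stop in the same block, then that block has no deficit and so has enough odd letters for both.

Suppose two heads are adjacent. The block between them has no odd letters, and both arrows point into it. At most one of them is of type (iii), so this block has a deficit. No trace was abandoned there, so we may discard one of the two shortcuts.

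Finally, suppose that $w$ is cyclic and the remaining shortcuts cover every letter. Then every even letter is an arrow, and nothing has been abandoned or discarded. The values $\nu$ along a shortcut sum to $-1$ if its head is of type (ii), and to $0$ otherwise. There are as many arrows as blocks. Distinct arrows of type (iii) point into distinct blocks, and none points into a block that is born first. So some arrow is of type (ii), and $D\ge1$. We may therefore discard one shortcut. In every case we obtain a packing of size at least $P-D$.
\end{proof}

\end{document}
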